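\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\EP}{\mathrm{EP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\LG}{{}^{\mathrm{L}}G}
\newcommand{\angles}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
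\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{hypothesis}[proposition]{Hypothesis}
\newtheorem{example}[proposition]{Example}

\title{$S$-groups of discrete series and Knapp--Stein cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\phi$ be a discrete L-parameter, with arbitrary monodromy, of a reductive $p$-adic group. We divide the discrete series whose Fargues--Scholze parameter is the semisimplification of $\phi$ into packets. Each packet is indexed by the irreducible projective representations of a subgroup of the centralizer of $\phi$, for one fixed cocycle. This indexing computes the ratios of formal degrees, the stable and endoscopic combinations of characters, the elliptic part of the cohomology of local shtuka spaces, and the $2$-cocycles of Knapp--Stein $R$-groups. There is no condition on the group or on $p$. The proof rests on a Langlands classification for sheaves on $\Bun_G$ and on a commutation relation between Hecke operators and a Chern class.
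\end{abstract}

\tableofcontents

\section{Introduction}
Let $G$ be a connected reductive group over a finite extension $F$ of $\mathbb{Q}_p$. The tempered dual of $G(F)$ is built in two steps. One starts with the discrete series $\sigma$ of the Levi subgroups. One then decomposes $I^G_P(\sigma)$, whose commuting algebra is the group algebra of the Knapp--Stein group $R_\sigma$ twisted by a class $\mathbf{c}_\sigma\in H^2(R_\sigma,\C^\times)$.

The refined local Langlands conjecture describes both steps by centralizers in the dual group. The discrete series with parameter $\phi$, on all inner forms at once, should be indexed by the irreducible representations $\rho$ of $S_\phi=Z_{\hat G}(\phi)$. Their formal degrees should be proportional to $\dim\rho$ \cite{HII}. The sums $\sum_\rho\tr\rho(s)\,\Theta_\rho$ should be endoscopic, and stable for $s=1$. Finally, Arthur \cite{Ar89,Ar96} predicts that $\mathbf{c}_\sigma$ is the obstruction to extending $\rho$ from the $S$-group of the Levi subgroup to its stabilizer in the $S$-group of $G$.

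For quasisplit classical groups this picture is part of the endoscopic classification \cite{Ar13}, and the cocycles are trivial. For the inner forms of $\SL(N)$, Hiraga and Saito \cite{HS} indexed each packet by the representations of a central extension by $\C^\times$. Chao and Li \cite{CL} used this to prove Arthur's formula for $\mathbf{c}_\sigma$, and found that the class can be non-trivial. Both approaches depend on a comparison with $\mathrm{GL}(N)$.

For general $G$, Fargues and Scholze \cite{FS} attach a semisimple parameter to every irreducible representation. When that parameter is irreducible, their spectral action makes $\Rep(S_\phi)$ act on the corresponding supercuspidal representations \cite[X.2]{FS}. In that case Fu \cite{Fu} proved stability, and Kazhdan and Varshavsky \cite{KV} found an endoscopic decomposition. Both use the character formula of Hansen, Kaletha and Weinstein \cite{HKW}, as does Hansen's work on the stable Bernstein center \cite{Ha}. Comparisons with other correspondences are given in \cite{CF,DHKZ}, and the spectral side at discrete parameters is studied in \cite{BK}.

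A discrete parameter $\phi$ with non-trivial monodromy raises two new difficulties. Hecke operators no longer preserve the discrete series, nor even the semistable locus of $\Bun_G$. Moreover, the semisimplification $\phi^{\mathrm{ss}}$ has infinite centralizer modulo the center. This article treats all discrete parameters.

Take $G$ quasisplit. Let $\Pi_\phi$ be the set of discrete series of the inner forms $G_b$, for $b\in B(G)$ basic, whose Fargues--Scholze parameter is $\phi^{\mathrm{ss}}$. Every reductive group is of the form $G_b$ after a harmless enlargement of its center. In Theorems \ref{thm:main} and \ref{thm:cocycle} we divide $\Pi_\phi$ into packets. To each packet $\Pi$ we attach a subgroup $S_\Pi\subset S_\phi$, a central extension $\tilde S_\Pi$ of it by $\C^\times$, and a bijection $\pi\mapsto\rho_\pi$ from $\Pi$ onto the irreducible representations of $\tilde S_\Pi$ on which $\C^\times$ acts tautologically. They have the following properties.
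\begin{enumerate}
\item The central character of $\rho_\pi$ determines the inner form, and the formal degree of $\pi$ is proportional to $\dim\rho_\pi$.
\item The character $\sum_\pi\dim\rho_\pi\,\Theta_\pi$ is stable on each $G_b$. On elliptic tori, $\sum_\pi\tr\rho_\pi(s)\,\Theta_\pi$ has only $\kappa$-components with $\kappa$ conjugate to $s$.
\item Kottwitz's formula for the cohomology of local shtuka spaces holds for the elliptic part, including the semisimplified Weil group action.
\item If the group is a Levi subgroup of a larger one, then $\tilde S_\Pi$ is normal in a larger extension, which is the same for all members of $\Pi$ and all inner forms. The Knapp--Stein class of $\pi$ is the obstruction to extending $\rho_\pi$ inside it.
\end{enumerate}

This falls short of the full conjecture. We do not prove that $\Pi_\phi$ consists of exactly one packet, that $S_\Pi=S_\phi$, or that $\tilde S_\Pi$ splits. We also do not address whether every discrete series has a discrete parameter, or the zeros of Plancherel measures. Proposition \ref{prop:exact} shows that the first three statements hold whenever the endoscopic character identities for $\phi$ are known and compatible with \cite{FS}. In that case we obtain Arthur's formula for the cocycle in every ambient group, without twisted endoscopy.

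The proof has two parts. We first divide the category of sheaves on $\Bun_G$ by the geometric Eisenstein series that violate Casselman's criterion. Hecke operators act on the quotient, and a wall-crossing argument shows that it is semisimple, with the discrete series as simple objects. This step uses the results of Hamann, Hansen, Imai and Scholze \cite{HHS,HI}. It is in the spirit of Franke's filtration \cite{Fr} and of Dat's work on Drinfeld spaces \cite{Da}.

We then show that this module category comes from a group which is finite modulo the center. The tool is a Chern class on the Hecke stack, whose commutator with a second Hecke operator is the class of the diagonal times the Casimir tensor. Relations of this kind over global function fields are due to Liu and Wang \cite{LW,Liu,Wa}. We prove the version needed on the Fargues--Fontaine curve.

\paragraph{Organization of this article}
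Notation and quoted results are collected in \S\ref{sec:prelim}. The quotient category is computed in \S\ref{sec:quotient}, and the commutation relation is proved in \S\ref{sec:comm}. The groups $S_\Pi$ are constructed in \S\ref{sec:S}. The main theorems are stated and proved in \S\ref{sec:main}, which ends with examples.

\section{Preliminaries}\label{sec:prelim}
\subsection{Conventions}
\paragraph{Fields and groups}
Let $\Gamma$ and $W_F$ be the Galois and Weil groups of $F$. Fix $\ell\neq p$ and identify $\overline{\mathbb{Q}}_\ell$ with $\C$. From now on $G$ is quasisplit, and $\LG$ is a finite Galois form of its L-group. Put $\hat Z=Z(\hat G)^\Gamma$. Let $\g$ be the Lie algebra of $\hat G_{\mathrm{der}}$, identified with its dual by the Killing form.

Kottwitz's map $b\mapsto\chi_b$ identifies the basic elements of $B(G)$ with the characters of $\hat Z$. We choose its sign, also for tori, so that a Hecke operator $T_V$ adds the central character of $V$. The Kottwitz sign of $G_b$ is $e(G_b)$. By \cite[\S5.1]{Ka}, any connected reductive group $G'$ embeds in some $G_b$ with the same derived group, in such a way that $G_b(F)$ is generated by $G'(F)$ and its own center.

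\paragraph{Representations}
A \emph{discrete series} is an irreducible, essentially square-integrable representation. For a central extension $\tilde S$ by $\C^\times$, let $\Rep_-(\tilde S)$ be the category of its algebraic representations on which $\C^\times$ acts tautologically. Its set of simple objects is $\Pi_-(\tilde S)$.

\paragraph{Combinatorics}
Let $P=MU$ be a parabolic subgroup, and let $\bar C_P\subset\mathfrak{a}^G_M$ be its closed chamber. For $b\in B(M)$ basic, $\nu_b$ denotes the projection to $\mathfrak{a}^G_M$ of the Newton point. For an irreducible representation $\sigma$ of $M_b(F)$, the real part of its central character gives $\epsilon(\sigma)\in(\mathfrak{a}^G_M)^*$. We fix a Weyl-invariant Euclidean norm. The parabolic subgroup defined by a vector $X$ is $P(X)$.

\subsection{L-parameters}\label{sec:param}
Let $\cW$ be the pro-algebraic group whose representations are the finite-dimensional $\ell$-adic representations of $W_F$. By the monodromy theorem,
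\[ \cW=\mathbb{G}_a\times\cW',\qquad \cW'=\mathbb{G}_a\rtimes\cW_{\mathrm{red}}, \]
with $\cW_{\mathrm{red}}$ pro-reductive. The central factor is generated by the logarithm $y$ of the unipotent part of Frobenius. The other $\mathbb{G}_a$ is generated by the monodromy operator $N$. The cohomology of $\cW^I$ is the continuous cohomology of $W_F^I$. The group $\cW'$ has cohomological dimension one, and $H^1(\cW',E(1))$ is the space of coinvariants $E_{\cW'}$. The homology complexes are
\[ C_*(\cW,E)=R\Gamma(\cW,E(1))[2],\qquad C_*(\cW',E)=R\Gamma(\cW',E(1))[1]. \]
The first is the cone of $y$ acting on the second. Restriction of cohomology to $\cW'$ is the projection of this cone onto $C_*(\cW',E)[1]$.

Let $\lambda:W_F\to\LG$ be semisimple, and put $V_\lambda=\g(-1)^\lambda$. Its dual is $\g(1)^\lambda$. The parameters $\phi:W_F\times\SL_2\to\LG$ with $\phi^{\mathrm{ss}}=\lambda$ correspond to the orbits of $Z_{\hat G}(\lambda)$ on $V_\lambda$, which are finite in number \cite[\S4]{Vo}. We call $\phi$ \emph{essentially bounded} if $\mathrm{Ad}\,\phi(W_F)$ is bounded. We call it \emph{discrete} if $S_\phi/\hat Z$ is finite; it is then essentially bounded.

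\begin{lemma}\label{lem:param}
\begin{enumerate}
\item An essentially bounded parameter is determined up to conjugacy by its semisimplification.
\item Let $N\in V_\lambda$ and $e\in\g(1)^\lambda$ commute, and suppose their common centralizer in $\g^\lambda$ is zero. Let $W$ be a finite group acting on $\LG$ by pinned automorphisms, and let $K\subset\hat G\rtimes W$ fix $(\lambda,N,e)$. Then $K$ centralizes a discrete parameter $\phi$ with $\phi^{\mathrm{ss}}=\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi$ be essentially bounded, with monodromy $N'$. Comparing absolute values shows that $\g^\lambda$ and $V_\lambda$ are the spaces of weight $0$ and $2$ in the $\SL_2$-module $\g^{\phi(W_F)}$. So $\mathrm{ad}\,N':\g^\lambda\to V_\lambda$ is onto, and $N'$ lies in the open orbit. This proves (1).

In (2), $K$ acts on $\g$ through a finite group. Put $\mathfrak{h}=(\g^\lambda)^K$ and $V=V_\lambda^K$. The point $(N,e)$ of $V\times V^*$ lies in the zero fibre of the moment map of $\mathfrak{h}$, so its orbit is isotropic. Hence $\dim\mathfrak{h}\le\dim V$. The same argument gives $\dim\g^\lambda\le\dim V_\lambda$.

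There are finitely many orbits on $V$, so some $N'\in V$ has zero centralizer in $\mathfrak{h}$. The Jacobson--Morozov theorem in $\g^K$ turns $(\lambda,N')$ into a parameter $\phi$ centralized by $K$. Some power of $\mathrm{Ad}\,\phi(\mathrm{Frob})$ commutes with both $\phi$ and $K$, and therefore has finite order. Thus $\phi$ is essentially bounded. The surjection $\mathrm{ad}\,N':\g^\lambda\to V_\lambda$ is then bijective for dimension reasons, so $\phi$ is discrete.
\end{proof}

\subsection{Knapp--Stein $R$-groups}\label{sec:KS}
Suppose a finite group acts on a $\C$-linear category and fixes the class of a simple object $x$. The pairs $(w,\ wx\xrightarrow{\sim}x)$ form a central extension of the group. We call its class the \emph{obstruction} of $x$. For a representation of a normal subgroup, this is Mackey's obstruction to extending it.

Let $\sigma$ be a unitary discrete series of a Levi subgroup $M$, with stabilizer $W_\sigma=W^0_\sigma\rtimes R_\sigma$ in $W(M)$. The normalized intertwining operators are multiplicative in the representatives of Weyl elements. Consequently the inflation of $\mathbf{c}_\sigma$ to $W_\sigma$ is the obstruction to extending $\sigma$ to its stabilizer in $N_G(M)(F)$; see \cite[\S2]{Ar93} and \cite[\S2.3]{CL}. This inflation determines $\mathbf{c}_\sigma$. It is trivial if $\sigma$ is generic \cite{Sh}.

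\subsection{Sheaves on $\Bun_G$}\label{sec:bun}
We use the sheaf theory of \cite{FS}, in the form adopted in \cite{HHS} and based on \cite{Sc}. Let $\Lambda$ be the lattice in the split center of $G(F)$ defined by a uniformizer, and fix a character $\zeta$ of $\Lambda$. We work in $D(\Bun_G)\otimes_{\C[\Lambda]}\C_\zeta$, and use the same $\Lambda$ for Levi subgroups. Thus stalks are complexes of representations on which $\Lambda$ acts by $\zeta$, and Ext groups and Euler--Poincar\'e pairings $\EP$ are taken among these. All functors and transformations below are $\C[\Lambda]$-linear, since their kernels are pulled back, component by component, from the adjoint group.

Let $\cC(G)$ be the category of objects with finitely many non-zero stalks, each having total cohomology of finite length. These are the objects that are both compact and universally locally acyclic (ULA). We need the following facts.

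\begin{itemize}
\item[(B1)] The stalk functor $i_b^*$ has a left adjoint $i_{b\sharp}$, and both preserve compact objects. The cone of $i_{b\sharp}\tau\to i_{b!}\tau$ is supported on the open set of $b'<b$ \cite[V, VII.7]{FS}.
\item[(B2)] For $V\in\Rep(\LG^I)$, the Hecke operator $T_V$ preserves $\cC(G)$ and carries an action of $W_F^I$. These operators are monoidal and compatible with fusion. If the Weil group is forgotten, they come from an action of $\Rep(\hat G)$. Excursion operators give a Hecke-stable decomposition $\cC(G)=\bigoplus_\lambda\cC_\lambda$ \cite[IX]{FS}.
\item[(B3)] The normalized functors $\Eis_P=\Eis_{P!}$ send $\cC(M)$ to $\cC(G)$ \cite{HHS} and are transitive \cite{HI}. For $b\in B(M)$ basic, put
\[ E(P,b,\sigma)=\Eis_P(i_{b!}\sigma). \]
If $\nu_b=0$, this is the extension by zero of the parabolic induction of $\sigma$ to $G_b(F)$. Any $b\in B(G)$ comes from a basic element of the centralizer of $\nu_b$. The objects
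\[ j_{b\sharp}\tau:=E(P(\nu_b),b,\tau),\qquad j_{b!}\tau:=E(P(-\nu_b),b,\tau) \]
are $i_{b\sharp}\tau'$ and $i_{b!}\tau'$, for one and the same shifted unramified twist $\tau'$ of $\tau$ \cite{HI}.
\item[(B4)] Fargues--Scholze parameters are compatible with central characters and parabolic induction. If $\tau$ is irreducible, then $j_{b\sharp}\tau$ and $j_{b!}\tau$ lie in $\cC_\lambda$, where $\lambda$ is the parameter of $\tau$ viewed in $\LG$ \cite[I.9.6, IX.7]{FS}, \cite{HI}.
\end{itemize}

The center of $G(F)$ acts on the identity functor. So $\cC(G)$ also decomposes by generalized central character, compatibly with Hecke operators and Eisenstein functors.

\section{The discrete quotient}\label{sec:quotient}
\subsection{Negligible data}
\begin{definition}
A \emph{datum} $(P,b,\sigma)$ consists of a parabolic subgroup $P=MU$, a basic $b\in B(M)$ and an irreducible representation $\sigma$ of $M_b(F)$. It is \emph{negligible} if some non-zero $X\in\bar C_P$ satisfies $\angles{\epsilon(\sigma),X}\ge0$. We call such an $X$ a \emph{witness}, and we also call $E(P,b,\sigma)$ negligible.
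\end{definition}

\begin{lemma}\label{lem:basic}
Let $b\in B(G)$ be basic.
\begin{enumerate}
\item If $\pi,\pi'$ are discrete series of $G_b(F)$, then $R\Hom(\pi,\pi')$ is $\C$ for $\pi\simeq\pi'$ and zero otherwise.
\item If $I$ is a negligible parabolic induction and $\pi$ is a discrete series, then $R\Hom(I,\pi)=0$.
\item Every irreducible $\tau$ lies in the thick subcategory generated by the discrete series and the negligible parabolic inductions with the same cuspidal support.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is Meyer's theorem \cite{Me}. By Casselman's criterion, the exponents of $\pi$ along $\bar P$ are negative on $\bar C_P\smallsetminus\{0\}$. Second adjointness then gives (2).

If $\tau$ is essentially tempered but not discrete, it is a summand of an induction with $\epsilon(\sigma)=0$. If $\tau$ is not essentially tempered, its standard module is negligible, and the other constituents of that module have smaller Langlands exponents. Induction gives (3).
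\end{proof}

We shall use the following observation twice. Let $Q=LU$ be parabolic, and let $0\neq X\in\bar C_Q$. Let $B\in\cC(L)$ have a generalized central character whose real part is non-negative on $X$. Then $B$ is a finite extension of shifts of objects $j_{b'!}\tau$, with $b'$ in the support of $B$. By transitivity,
\begin{equation}\label{eq:obs}
\Eis_Q(B)\text{ is a finite extension of shifts of negligible objects }E(P',b',\tau),
\end{equation}
all with witness $X$.

\begin{lemma}\label{lem:stable}
Hecke operators preserve the thick subcategory generated by the negligible objects.
\end{lemma}
\begin{proof}
Write $\Eis_P(B)$, up to shift, as $\mathfrak{p}_!\mathfrak{q}^*B'$, where $B'$ is the twist of $B$ by $\delta_P^{1/2}$. We follow the argument of \cite{BG}, with the leg fixed at a geometric point.

The semi-infinite orbits stratify $\Bun_P\times_{\Bun_G}\Hck_G$ by the components of $\Hck_P$. Finitely many strata meet the support of the Satake sheaf $\cS_V$. Consider the map $\Hck_P\to\Hck_M\times_{\Bun_M}\Bun_P$ that remembers the modified $P$-bundle. It is a base change of $\Gr_P/L^+P\to\Gr_M/L^+P$. By \cite[VI.7]{FS}, the direct image with proper supports of $\cS_V$ under this map is, on each component, a shifted Satake sheaf of $M$.

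By base change and the projection formula, $T_V\mathfrak{p}_!\mathfrak{q}^*B'$ is therefore a finite extension of shifts of objects $\mathfrak{p}_!\mathfrak{q}^*T_{V'}B'$, with $V'\in\Rep(\hat M)$. Since $T_{V'}$ preserves central characters, \eqref{eq:obs} applies.
\end{proof}

\subsection{Computation of the quotient}
Fix a semisimple parameter $\lambda$ whose central character restricts to $\zeta$ on $\Lambda$. We assume the following until Proposition \ref{prop:hyp}, which verifies it for all discrete parameters.

\begin{hypothesis}\label{hyp}
There is no datum $(P,b,\sigma)$ with $P$ maximal and $\epsilon(\sigma)=0$, such that $\sigma$ is a discrete series whose parameter in $\LG$ is $\lambda$.
\end{hypothesis}

Let $\cN$ be the thick subcategory of $\cC(G)$ generated by the negligible objects and by the $\cC_{\lambda'}$ with $\lambda'\neq\lambda$. Put $\cQ=\cC(G)/\cN$.

\begin{theorem}\label{thm:quotient}
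The objects $i_{b!}\pi$, with $b$ basic and $\pi$ a discrete series of parameter $\lambda$, give an equivalence $\cQ\simeq\bigoplus_{(b,\pi)}\mathrm{Perf}(\C)$.
\end{theorem}
\begin{proof}
For a datum with $\nu_b\neq0$, put $\nu^*=\nu_b$ if $\angles{\epsilon(\sigma),\nu_b}>0$, and $\nu^*=-\nu_b$ otherwise. Let $\cN_0\subset\cN$ be the thick subcategory generated by
\begin{itemize}
\item the $\cC_{\lambda'}$ with $\lambda'\ne\lambda$;
\item the negligible objects with $\nu_b=0$;
\item the objects $E(P(\nu^*),b,\tau)$, for $b\in B(G)$ not basic and $\tau$ irreducible.
\end{itemize}
The last family contains exactly one of $j_{b\sharp}\tau$ and $j_{b!}\tau$ for each $(b,\tau)$.

\emph{Step 1: the quotient by $\cN_0$.} Let $O$ be a finite open subset of $B(G)$, and let $b$ be a closed point of $O$ that is not basic. The objects supported on $O$ are generated by three subcategories: the chosen $j_{b\sharp}\tau$, the objects supported on $O\smallsetminus\{b\}$, and the chosen $j_{b!}\tau$. There are no morphisms from one of these to a later one. This follows from adjunction, together with central characters in the case of the first and third. The quotient by the two outer subcategories is therefore the middle one.

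Removing the non-basic points one at a time leaves the basic strata, where Lemma \ref{lem:basic} applies. So $\cC(G)/\cN_0$ has the asserted form.

It remains to prove that every negligible $E(P,b,\sigma)$ lies in $\cN_0$. We use induction on $\|\nu_b\|$, which takes a discrete set of values. We may assume $\nu_b\neq0$. Let $X$ be a witness.

\emph{Step 2: $X$ is not a negative multiple of $\nu^*$.} The segment $[X,\nu^*]$ avoids $0$, and $\epsilon(\sigma)$ is non-negative on it. Choose generic interior points $X_n$ of $\bar C_P$ that tend to $X$. Each segment $[X_n,\nu^*)$ crosses walls one at a time, and only those of roots that do not vanish on $\nu_b$. Infinitely many $n$ give the same gallery $P=P_0,\dots,P_r$. Each closed wall $\bar C_{P_i}\cap\bar C_{P_{i+1}}$ of this gallery meets $[X,\nu^*]$.

Since $\nu^*\in\bar C_{P_r}$, transitivity shows that $E(P_r,b,\sigma)$ is an extension of generators of $\cN_0$.

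Let $Q=LU$ be the parabolic subgroup generated by $P_i$ and $P_{i+1}$. Then $M$ is maximal in $L$, and $b$ is not basic in $L$. So $E(P_i,b,\sigma)$ and $E(P_{i+1},b,\sigma)$ are, in some order, the images under $\Eis_Q$ of $j_{b\sharp}\sigma$ and $j_{b!}\sigma$ formed on $\Bun_L$. By (B1), the cone between the latter two objects is supported on elements $b'<b$ of $B(L)$. These have Newton points of smaller norm. By \eqref{eq:obs} and induction, $\Eis_Q$ sends this cone into $\cN_0$. Going back along the gallery, we get $E(P,b,\sigma)\in\cN_0$.

\emph{Step 3: $X$ is a negative multiple of $\nu^*$.} This forces $\angles{\epsilon(\sigma),\nu_b}=0$ and $\nu_b\in\bar C_P$. By transitivity it suffices to treat $j_{b\sharp}\tau$, with $\tau$ irreducible and $\angles{\epsilon(\tau),\nu_b}=0$. Let $M$ now be the centralizer of $\nu_b$.

If $M$ is not maximal, choose $X'\in\mathfrak{a}^G_M$ not proportional to $\nu_b$, with $\angles{\epsilon(\tau),X'}\ge0$. For small $t>0$, the vector $\nu_b+tX'$ is a witness to which Step 2 applies.

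If $M$ is maximal, then $\epsilon(\tau)=0$. By Lemma \ref{lem:basic}(3) for $M$, we may replace $\tau$ by a discrete series or by an induction that is negligible for $M$. For a discrete series, Hypothesis \ref{hyp} and (B4) put $j_{b\sharp}\tau$ in some $\cC_{\lambda'}$ with $\lambda'\ne\lambda$. For an induction with witness $X'$, Step 2 applies again with $\nu_b+tX'$.
\end{proof}

We write $\pi$ for the image of $i_{b!}\pi$ in $\cQ$. By Lemma \ref{lem:stable}, Hecke operators and the transformations between them descend to $\cQ$. For $V\in\Rep(\LG^I)$ we have
\begin{equation}\label{eq:matrix}
T_V\pi=\bigoplus_{\pi'}\pi'\otimes\mathcal{H}_V(\pi',\pi),
\end{equation}
a finite sum in which each $\mathcal{H}_V(\pi',\pi)$ is a bounded complex of representations of $\cW^I$.

\section{A commutation relation}\label{sec:comm}
\subsection{Residues along the diagonal}
Let $X=\mathrm{Div}^1$. It is proper and cohomologically smooth, with dualizing complex $K_X=\C(1)[2]$. Here $\C(1)$ is the local system given by the cyclotomic character. For $V\in\Rep(\LG^I)$, the Satake sheaf $\cS_V$ on the local Hecke stack over $X^I$ is ULA and relatively perverse \cite[VI]{FS}.

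Let $U,V\in\Rep(\LG)$, and let $a:\cS_{\mathbf{1}}\to\cS_U\otimes K_X$ be a morphism over $X$. Over $X^2$, with coordinates $(x_0,x_1)$, convolution with $\cS_V$ on either side gives
\[ a\star1,\ 1\star a:\ \cS_{\mathbf{1}\boxtimes V}\longrightarrow\cS_{U\boxtimes V}\otimes x_0^*K_X . \]
Away from the diagonal $\Delta$, both maps are the exterior product $a\boxtimes1$. Their difference therefore lifts canonically to $\Delta_*\Delta^!$ of the target. Since $\cS_{U\boxtimes V}$ is ULA, we have $\Delta^!(\cS_{U\boxtimes V}\otimes x_0^*K_X)=\cS_{U\otimes V}$. The lift is thus a morphism of representations
\[ \res_V(a):V\to U\otimes V, \]
natural in $V$. The difference $a\star1-1\star a$ is its image under the Gysin map of $\Delta$.

\begin{lemma}
The maps $\res_V(a)$ are given by the action of a single $\LG$-invariant tensor $\res(a)\in U\otimes\mathrm{Lie}\,\hat G$.
\end{lemma}
\begin{proof}
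Repeat the construction over $X^3$, with $V\boxtimes V'$ in place of $V$. This gives a morphism with support in $\{x_0=x_1\}\cup\{x_0=x_2\}$. Off the small diagonal, it is the sum of the Gysin images of $\res_V(a)\boxtimes1$ and $1\boxtimes\res_{V'}(a)$.

The small diagonal has codimension two, and there are no negative Ext groups between Satake sheaves. So the complex of morphisms with support in the small diagonal lies in degrees $\ge2$, and the equality holds over all of $X^3$. Restriction to $x_1=x_2$ gives
\[ \res_{V\otimes V'}(a)=\res_V(a)\otimes1+1\otimes\res_{V'}(a). \]
The lemma follows by Tannaka duality.
\end{proof}

\begin{proposition}\label{prop:casimir}
There is a morphism $a:\cS_{\mathbf{1}}\to\cS_\g\otimes K_X$ whose residue is the Casimir tensor in $\g\otimes\g$.
\end{proposition}
\begin{proof}
Let $\theta$ run over the coroots of the highest roots $\alpha$ of the geometric simple factors of $G$. Let $V_0=\bigoplus V_\theta$, a representation of $\LG$.

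The root $\alpha$ is the only one with $\angles{\alpha,\theta}\ge2$. So the map $f$ from the Schubert cell $\Gr_\theta$ to the flag variety of $\theta$ is a torsor under a line bundle \cite[VI.2.4]{FS}. Up to a twist pulled back from $X$, this line bundle is the one associated with $\alpha$. The isomorphism $\C\simeq f_!\C(1)[2]$ is an $L^+G$-equivariant Thom class, and its support is proper because the flag variety is. Extending by zero and summing over $\theta$, we obtain a class in $H^2(-,\C(1))$ of the support of $\cS_{V_0}$. On each open cell it is the Euler class of the line bundle.

Multiplication by this class is a morphism $c:\cS_{V_0}\to\cS_{V_0}\otimes K_X$. By duality it corresponds to $a_0:\cS_{\mathbf{1}}\to\cS_U\otimes K_X$, where $U=\End(V_0)$.

We claim that $\res(a_0)$ acts non-trivially on each $V_\theta$. The residue is \'etale local along $\Delta$, so we may assume that $G$ is split. It suffices to show that $c\star1\neq1\star c$ on $\cS_{V_\theta\boxtimes V_\theta}$.

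Let $D_0,D_1$ be the universal divisors over $X^2$. Modifying the trivial bundle by $\theta(D_0+D_1)$ gives a section of the Hecke stack over $X^2$. Both convolution maps are isomorphisms along this section, and the sheaf restricts to a shifted local system of rank one. There $c\star1$ and $1\star c$ are the Euler classes of two line bundles. One is formed before the modification at $D_1$ and the other after it. Since $\angles{\alpha,\theta}=2$, they differ by $\mathcal{O}(\pm2D_1)|_{D_0}$.

Now fix $D_1$ at a geometric point $\mathrm{Spd}\,C$. The \'etale site of $X\times\mathrm{Spd}\,C$ is that of the Fargues--Fontaine curve (over $\breve F$, modulo Frobenius), and $\mathcal{O}(D_1)|_{D_0}$ is the line bundle of a divisor of degree one. By Kummer theory, its Euler class is the cycle class of that point. This class has trace one, so it is non-zero. This proves the claim.

The image of $\res(a_0):U^*\to\mathrm{Lie}\,\hat G$ is an ideal, and by the claim it contains $\g$. Choose an equivariant section $\g\to U^*$, and compose $a_0$ with its transpose.
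\end{proof}

\subsection{Relation to Hecke operators}
The morphism $a$ gives a $\cW$-equivariant transformation $\mathrm{id}\to T_\g(1)[2]$ of functors on $\cQ$. Equivalently, it gives
\[ a:\mathrm{id}\to C_*(\cW,T_\g). \]
We identify $T_\g T_V$ and $T_VT_\g$ with $T_{\g\boxtimes V}$, on which two copies $\cW_0$ and $\cW_1$ of $\cW$ act. Let $\Omega:V\to\g\otimes V$ be the action of the Casimir tensor.

\begin{proposition}\label{prop:comm}
As a $\cW_1$-equivariant transformation, $aT_V-T_Va$ is the composite
\[ T_V\xrightarrow{\ \Omega\ }T_{\g\otimes V}\longrightarrow C_*(\cW_0,T_{\g\boxtimes V}). \]
The second arrow is the canonical map to homology, restricted to the diagonal copy of $\cW$.
\end{proposition}
\begin{proof}
Let $x_1:X^2\to X$ be the projection. The functor $x_{1!}(-\otimes x_0^*K_X)$ is left adjoint to $x_1^*$, so on representations it is $C_*(\cW_0,-)$. It carries the Gysin map of the section $\Delta$ to the restriction along $\Delta$ of the unit of this adjunction. Now apply Proposition \ref{prop:casimir}, changing the sign of $a$ if necessary.
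\end{proof}

\begin{corollary}\label{cor:comm}
Let $a':\mathrm{id}\to C_*(\cW',T_\g)[1]$ be the restriction of $a$ to $\cW'$.
\begin{enumerate}
\item If the action of $\cW_1$ is forgotten, then $a'T_V=T_Va'$.
\item Let $Y$ be the cone of $y:T_V\to T_V$. Up to sign, $a'Y-Ya'$ is the composite
\[ Y\to T_V[1]\xrightarrow{\ \Omega\ }T_\g T_V[1]\to T_\g Y[1]\to C_*(\cW',T_\g)Y[1]. \]
\end{enumerate}
\end{corollary}
\begin{proof}
Put $K=C_*(\cW'_0,T_{\g\boxtimes V})$, a module over $\C[y_0,y_1]$. The composite in Proposition \ref{prop:comm} factors as $T_V\to K\to\mathrm{cone}(y_0|K)$. Here $y$ acts on $K$ by $y_0+y_1$, and on the cone by $y_1$. The second map is equivariant through the null-homotopy of $y_0$ on its own cone, which is given by the identity of $K$.

After projection to $K[1]$, the underlying map is zero. This gives (1). Its equivariance homotopy is the map $T_V\to K$, and passing to the cones of $y$ gives (2).
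\end{proof}

\section{The $S$-groups}\label{sec:S}
\subsection{Packets and central elements}\label{sec:central}
Let $\cM$ have the same objects as $\cQ$, with morphisms $\bigoplus_n\Ext^n_\cQ$. It is a semisimple abelian category on which $\Rep(\hat G)$ acts.

\begin{definition}
The \emph{packet} of a simple object $\pi$ is the set of simple summands of the objects $T_V\pi$, for $V\in\Rep(\hat G)$.
\end{definition}

Since $T_V$ and $T_{V^\vee}$ are adjoint, the packets form a partition. Since $\pi$ is a summand of $T_{V^\vee}T_V\pi$ for $V\ne0$, each packet meets every basic stratum. Fix a packet $\Pi$, and replace $\cQ$ and $\cM$ by the summands that it spans.

Choose a non-zero object $B_0$ on the stratum $b=1$. There is a $\hat G$-algebra $R$ such that
\[ \Hom_\cM(T_UB_0,T_VB_0)=(\Hom(U,V)\otimes R)^{\hat G}, \]
and $\cM$ is the category of summands of the equivariant $R$-modules $V\otimes R$. The group $\hat Z$ acts trivially on $R$. An invariant ideal of $R$ is the same as a Hecke-stable ideal of morphisms in $\cM$. Hence $R$ has no invariant ideals other than $0$ and $R$.

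If a transformation $T_U\to T_{U'}$ of even degree commutes with all $T_V$, its matrix entries are central in $R$. By fusion, this applies to the action of $\cW$ on the $T_U$. By Corollary \ref{cor:comm}(1), it also applies to the transformation $\mathrm{id}\to T_\g[2]$ underlying $a$. Let $Z\subset R$ be the central subalgebra generated by all these entries. It is finitely generated.

A point of $\mathrm{Spec}\,Z$ is determined by a homomorphism $\varphi:\cW\to\LG$ and an element $e\in\g(1)$ fixed by $\varphi$. By the definition of excursion operators, the semisimplification of $\varphi$ is conjugate to $\lambda$.

\begin{lemma}\label{lem:orbit}
The ring $Z$ is a domain, and $\mathrm{Spec}\,Z$ has a dense $\hat G$-orbit. Let $K_0$ be the stabilizer of a point $(\varphi,e)$ of this orbit, and let $R_0$ be the fibre of $R$ at that point. Then $\cM$ is the category of summands of the $K_0$-equivariant $R_0$-modules $V\otimes R_0$. It is stable under tensor product with $\Rep(K_0)$.
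\end{lemma}
\begin{proof}
Every non-zero invariant ideal of $Z$ generates $R$, so a product of such ideals is non-zero. The minimal primes are invariant because $\hat G$ is connected. Hence $Z$ is a domain. The $Z$-torsion of $R$ is a proper invariant ideal, so it vanishes.

Let $f$ be an invariant rational function, with ideal of denominators $I$. Then $fR=fIR\subset R$. So $f$ lies in the finite-dimensional algebra $R^{\hat G}$, and is therefore constant. Rosenlicht's theorem now gives a dense orbit.

The ideal of the boundary of this orbit generates $R$. So $R$-modules are the same as modules over the restriction of $R$ to the orbit, which gives the description of $\cM$. The orbit is quasi-affine, so every representation of $K_0$ is the cokernel of a $K_0$-map between representations of $\hat G$. Since $\cM$ is semisimple, it is closed under cokernels. The last assertion follows.
\end{proof}

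We choose the point so that $\varphi=(\lambda,N,y)$. Then $N\in V_\lambda$, $e\in\g(1)^\lambda$ and $[N,e]=0$.

\subsection{Finiteness of the stabilizer}
\begin{lemma}\label{lem:y}
The endomorphism $y$ of $T_\g B$ is zero for every object $B$.
\end{lemma}
\begin{proof}
Embed $\g$ in $\g\otimes\g^*$ by $\mathrm{ad}$. Let $y$ act on the first leg of $T_{\g\boxtimes\g^*}$, and then contract. Since $y$ is central in $\cW$, this defines a $\cW$-invariant transformation $T_\g\to\mathrm{id}$. Equivalently, it defines $w:C_*(\cW,T_\g)\to\mathrm{id}$. By fusion, $w$ commutes with every $T_V$. In $\cM$, it is given by the Killing pairing with $y$.

Put $z=w\circ a$, an endomorphism of the identity functor. Proposition \ref{prop:comm} gives
\[ z_{T_\g\pi}-T_\g(z_\pi)=y\quad\text{on }T_\g\pi . \]
The left side is a scalar on each isotypic component, and the right side is nilpotent. So both vanish.
\end{proof}

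We next define a secondary invariant. Let $A$ be a $\cW'$-equivariant object of $\cQ$, and let $c:A\to A(1)[2]$ be an equivariant morphism. Since $\cW'$ has cohomological dimension one, $A$ is isomorphic to a sum $\bigoplus\pi\otimes E_\pi$, where the $E_\pi$ are graded representations with zero differential. Such an isomorphism splits $c$ as $c_0+c_1$, with
\[ c_0\in H^0(\cW',\Ext^2(A,A)(1)),\qquad c_1\in H^1(\cW',\Ext^1(A,A)(1))=\Ext^1(A,A)_{\cW'}. \]
Two such isomorphisms that agree on cohomology differ by $1+s$, with $s\in H^1(\cW',\Ext^{-1}(A,A))$. Passing from one to the other changes $c_1$ by $\pm[c_0,s]$. Hence the class
\[ \xi(A,c)\in\Ext^1(A,A)_{\cW'}\big/[c_0,\Ext^{-1}(A,A)] \]
of $c_1$ is well defined. It is preserved by isomorphisms of pairs $(A,c)$. It also commutes with exact $\C$-linear endofunctors of $\cQ$, since these are matrices of graded vector spaces.

\begin{proposition}\label{prop:finite}
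The common centralizer of $N$ and $e$ in $\g^\lambda$ is zero. In particular, $K_0/\hat Z$ is finite.
\end{proposition}
\begin{proof}
For an object $B$, compose $T_\g(a'_B)$ with the Lie bracket to obtain
\[ c_B:T_\g B\to T_\g B(1)[2]. \]
Its component $c_0$ is $\mathrm{ad}\,e$. Let $J$ be the quotient of the coinvariants $\End(\g)_{\cW'}$ by the commutators with $\mathrm{ad}\,e$. This is a representation of $K_0$, dual to the commutant of $(\lambda,N,e)$ in $\End(\g)$. By adjunction, $\xi(T_\g B,c_B)$ is a morphism
\[ \xi_B:B\to J\otimes B[1]. \]
It is natural in $B$, with the Koszul sign for morphisms of odd degree. By Corollary \ref{cor:comm}(1), $\xi$ commutes with $T_{\End(\g)}$, and hence with the quotient functor $J\otimes-$.

We claim that $\xi=0$. By the last two properties, the iterate $B\to J^{\otimes n}\otimes B[n]$ is alternating. So it vanishes for $n>\dim J$. On the other hand, if $B$ is simple and $\xi_B\neq0$, then $\xi_B$ is a split monomorphism, and so are all its iterates. This proves the claim.

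Now take $V=\g$ in Corollary \ref{cor:comm}(2). Since $\xi_{YB}$ and $Y(\xi_B)$ both vanish, so does the composite
\[ YB\to T_\g B[1]\xrightarrow{\ \Omega\ }J\otimes T_\g B[1]\to J\otimes YB[1]. \]
By Lemma \ref{lem:y}, the first arrow is a split epimorphism and the last is a split monomorphism. So the map of $K_0$-modules $\g\to J\otimes\g$ induced by $\Omega$ is zero.

Let $u\in\g$ centralize $(\lambda,N,e)$. Then $\mathrm{ad}\,u$ defines a linear form on $J$. Contracting the map $\g\to J\otimes\g$ with this form gives $\mathrm{ad}\,u$ itself. Hence $u=0$.
\end{proof}

\subsection{Identification of the category}
\begin{proposition}\label{prop:hyp}
Let $\phi$ be a discrete parameter. Then $\phi^{\mathrm{ss}}$ is not the parameter of a discrete series $\sigma$ in a datum $(P,b,\sigma)$ with $P\neq G$ and $\epsilon(\sigma)=0$. In particular, $\phi^{\mathrm{ss}}$ satisfies Hypothesis \ref{hyp}.
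\end{proposition}
\begin{proof}
We first show that the parameter $\lambda$ of any discrete series is the semisimplification of an essentially bounded parameter. We use induction on the semisimple rank. If $\lambda$ satisfies Hypothesis \ref{hyp}, the assertion follows from Proposition \ref{prop:finite} and Lemma \ref{lem:param}(2). Otherwise $\lambda$ is the parameter of a discrete series $\sigma$ of a proper Levi subgroup $M$, with $\epsilon(\sigma)=0$. By induction, $\lambda=\phi_M^{\mathrm{ss}}$ with $\phi_M$ essentially bounded for $M$. By compatibility with central characters, $\phi_M$ is also essentially bounded for $G$.

Now let $\sigma$ be as in the statement. The same reasoning gives an essentially bounded $\phi_M$ with $\phi_M^{\mathrm{ss}}=\phi^{\mathrm{ss}}$. By Lemma \ref{lem:param}(1), $\phi$ is conjugate to $\phi_M$. This is impossible, since $\phi_M$ is not discrete for $G$.
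\end{proof}

We need to keep track of automorphisms. Let $G^+$ be an $F$-group with identity component $G$, such that $G^+(F)$ maps onto $W=G^+/G$. The case $G^+=G$ is allowed. Then $W$ acts on $\Bun_G$, compatibly with all the constructions above. The Satake isomorphism is canonical \cite[VI.11]{FS}, so $W$ acts on $\hat G$ through the associated pinned automorphisms. By averaging, we may assume that $a$ is $W$-invariant.

\begin{theorem}\label{thm:category}
Let $\phi$ be discrete, and let $\Pi\subset\Pi_\phi$ be a $W$-stable packet. There exist
\begin{itemize}
\item a subgroup $S^+_\Pi\subset\hat G\rtimes W$ that centralizes $\phi$, contains $\hat Z$ and maps onto $W$;
\item a central extension $\tilde S^+_\Pi$ of it by $\C^\times$, with a lift of $\hat Z$ to a normal subgroup;
\item an equivalence $\cM\simeq\Rep_-(\tilde S_\Pi)$, where $\tilde S_\Pi$ is the preimage of $S_\Pi=S^+_\Pi\cap\hat G$.
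\end{itemize}
The equivalence is $W$-equivariant and takes $T_V$ to $V\otimes-$. Up to semisimplification, $W_F$ acts on $T_V$ through $\phi^{\mathrm{ss}}$. On the objects of the stratum $b$, the group $\hat Z$ acts by $\chi_b$.
\end{theorem}
\begin{proof}
In \S\ref{sec:central}, take $B_0=\bigoplus_{w\in W}w\pi$, with $\pi\in\Pi$ on the stratum $b=1$. This object is $W$-equivariant. So $\hat G\rtimes W$ acts on $R$, and it preserves $Z$ and the dense orbit. Let $K$ be the stabilizer of $(\varphi,e)$ in $\hat G\rtimes W$. It maps onto $W$ with kernel $K_0$. By Proposition \ref{prop:finite} and Lemma \ref{lem:param}, we can move the base point so that $K$ centralizes $\phi$.

The rest follows Ostrik's classification of module categories over finite groups \cite{Os}. The finite group $K_0/\hat Z$ acts on $R_0$ with finite multiplicities, because morphism spaces in $\cM$ are finite-dimensional. So $R_0$ is finite-dimensional. It has no proper non-zero $K_0$-stable ideal. It is therefore a product of matrix algebras, permuted transitively by $K_0$.

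Let $\End(E)$ be one factor, and let $S^+_\Pi$ be its stabilizer in $K$. Put
\[ \tilde S^+_\Pi=S^+_\Pi\times_{\mathrm{PGL}(E)}\mathrm{GL}(E). \]
Lift $\hat Z$ by letting it act trivially on $E$. Since $R_0$ is semisimple and $K_0$ is reductive, $\cM$ consists of all finite-dimensional $K_0$-equivariant $R_0$-modules. The functor $-\otimes_{R_0}E$ is then the required equivalence. The last assertion holds for $B_0$, hence for every $T_VB_0$.
\end{proof}

\section{Packets and $R$-groups}\label{sec:main}
\subsection{Characters and formal degrees}
Let $T\subset G$ be an elliptic maximal torus, and let $t\in T(F)$ be strongly regular. An element $\beta\in B(T)=X^*(\hat T^\Gamma)$ has basic image $b$ in $B(G)$, and it gives an element $t_\beta\in G_b(F)$. As $\beta$ runs over the fibre of $b$, the $t_\beta$ run over the conjugacy classes in one stable class. Every strongly regular elliptic class of $G_b(F)$ arises in this way.

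For a representation $\pi$ of $G_b(F)$, put $f_\pi(\beta)=e(G_b)\Theta_\pi(t_\beta)$ if $\beta$ lies over $b$, and $f_\pi(\beta)=0$ otherwise. Let $d(\pi)$ be the formal degree of $\pi$ divided by that of the Steinberg representation of $G_b(F)$.

\begin{theorem}\label{thm:main}
Let $\phi$ be a discrete L-parameter of $G$. Then $\Pi_\phi$ is a disjoint union of packets. For each packet $\Pi$ there are a subgroup $\hat Z\subset S_\Pi\subset S_\phi$, a central extension $\tilde S_\Pi$ split over $\hat Z$, and a bijection
\[ \Pi\xrightarrow{\ \sim\ }\Pi_-(\tilde S_\Pi),\qquad\pi\mapsto\rho_\pi, \]
with the following properties.
\begin{enumerate}
\item The representation $\pi$ belongs to $G_b(F)$ if and only if $\hat Z$ acts on $\rho_\pi$ by $\chi_b$. The set $\Pi_b$ of such $\pi$ is finite and non-empty.
\item The ratio $d(\pi)/\dim\rho_\pi$ is constant on $\Pi$.
\item Let $\tilde s\in\tilde S_\Pi$ have image $s$ in $\hat G$. For all $T$ and $t$, the function $\sum_\pi\tr\rho_\pi(\tilde s)f_\pi$ is a linear combination of the characters $\beta\mapsto\beta(\kappa)$, with $\kappa\in\hat T^\Gamma$ conjugate to $s$. In particular, $\sum_{\pi\in\Pi_b}\dim\rho_\pi\,\Theta_\pi$ is stable.
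\item Let $V\in\Rep(\LG)$, $\pi\in\Pi_b$ and $\pi'\in\Pi_{b'}$. In the Grothendieck group of $W_F$,
\[ \sum_n(-1)^n\Ext^n(i_{b'}^*T_Vi_{b!}\pi,\pi')^*=e(G_b)e(G_{b'})\,\Hom_{\tilde S_\Pi}\bigl(\rho_{\pi'},(V\circ\phi^{\mathrm{ss}})\otimes\rho_\pi\bigr). \]
The left side vanishes if $\pi'$ is a discrete series outside $\Pi$.
\end{enumerate}
\end{theorem}
\begin{proof}
The bijection and (1) come from Theorem \ref{thm:category}. With the notation of \eqref{eq:matrix}, put
\[ n_V(\pi',\pi)=\dim\Hom_{\tilde S_\Pi}(\rho_{\pi'},V\otimes\rho_\pi),\qquad m_V(\pi',\pi)=e(G_b)e(G_{b'})\,\chi(\mathcal{H}_V(\pi',\pi)). \]
The first number is the total dimension of the cohomology of $\mathcal{H}_V(\pi',\pi)$. So $|m_V|\le n_V$.

The functional $A\mapsto\EP(i_{b'}^*A,\pi')$ vanishes on the category $\cN_0=\cN$ of Theorem \ref{thm:quotient}. On the basic strata this is Lemma \ref{lem:basic}(2), and for $j_{b!}\tau$ it is clear. For $j_{b\sharp}\tau$, choose a surjection $G_b(F)\to\Z$ that is trivial on $\Lambda$. Then $\tau$ is the cone of an endomorphism of the compact object $\tau\otimes\C[\Z]$, and the vanishing follows from (B1). Consequently
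\begin{equation}\label{eq:EP}
\chi(\mathcal{H}_V(\pi',\pi))=\EP(i_{b'}^*T_Vi_{b!}\pi,\pi')=\EP(\pi,A_b),\qquad A_b:=i_b^*T_{V^\vee}i_{b'*}\pi'.
\end{equation}

The complex $A_b$ has finite length. By \cite[Proposition 6.4.5, Theorem 6.5.2]{HKW}, its character satisfies
\[ f_{A_b}(\beta)=\sum_\mu\dim V_\mu\,f_{\pi'}(\beta+\mu) \]
for $\beta$ over $b$, where $\mu$ runs over the weights of $\hat T$ in $V$. Modulo properly induced representations, $A_b$ is a combination of essentially tempered representations with parameter $\phi^{\mathrm{ss}}$. By Proposition \ref{prop:hyp}, these are all discrete series. Properly induced representations have zero elliptic character and zero pairing with $\pi$. So \eqref{eq:EP} gives the coefficients, and
\begin{equation}\label{eq:HKW}
\sum_\mu\dim V_\mu\,f_{\pi'}(\beta+\mu)=\sum_{\pi\in\Pi}m_V(\pi',\pi)f_\pi(\beta).
\end{equation}

Take $t$ near $1$, and compare the terms of homogeneity zero in the local character expansions. For $f_\pi$ this term is $\pm d(\pi)$, with a sign that depends only on $G$ \cite{HC,Ro}. Put $r(\pi)=d(\pi)/\dim\rho_\pi>0$. We obtain
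\[ \dim V\dim\rho_{\pi'}\cdot r(\pi')=\sum_\pi m_V(\pi',\pi)\dim\rho_\pi\cdot r(\pi)\le\sum_\pi n_V(\pi',\pi)\dim\rho_\pi\cdot r(\pi). \]
Also $\sum_\pi n_V(\pi',\pi)\dim\rho_\pi=\dim V\dim\rho_{\pi'}$. So $r(\pi')$ is at most a weighted average of the $r(\pi)$ with $n_V(\pi',\pi)\ne0$.

Let $\pi'$ maximize $r$ on $\Pi_b$, and let $V$ run over the representations that are trivial on $\hat Z$. It follows that $r$ is constant on $\Pi_b$. Using both $V$ and $V^\vee$, for an arbitrary irreducible $V$, shows that this constant does not depend on $b$. This proves (2). The inequality above is then an equality, which forces $m_V=n_V$.

Thus $\mathcal{H}_V(\pi',\pi)$ has cohomology only in the degrees $n$ with $(-1)^n=e(G_b)e(G_{b'})$. Apply the first equality of \eqref{eq:EP} to the generalized eigenspaces of each element of $W_F$. This gives (4).

By \eqref{eq:HKW}, the function in (3) is an eigenfunction of convolution with the weights of $V$, with eigenvalue $\tr(s|V)$. It is therefore a linear form on the coordinate ring of the fibre of $\hat T^\Gamma\to\hat G/\!\!/\hat G$ over $s$. This fibre is reduced, since $T$ is elliptic and so $\hat T^\Gamma\to\hat G/\hat G_{\mathrm{der}}$ has finite kernel. This proves the first assertion of (3). For $\tilde s=1$ the function is constant, so the character is stable on elliptic elements. It is then stable by \cite[Theorem 6.1]{Ar96}.
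\end{proof}

\subsection{Cocycles}
Let $P=MU$ be a standard parabolic subgroup of $G$. Let $\phi_M$ be a bounded discrete parameter of $M$, and let $\phi$ be its image in $\LG$. Put
\[ A=(Z(\hat M)^\Gamma\cap\hat G_{\mathrm{der}})^0,\qquad \mathfrak{N}_\phi=N_{S_\phi}(\hat M)/A . \]
The group $\mathfrak{N}_\phi$ is an extension of the stabilizer $W_\phi\subset W(M)$ of $\phi_M$ by $S_{\phi_M}/A$. Up to the center of $\hat G$, it is the group at the heart of Arthur's diagram \cite[\S7]{Ar89}, \cite[\S6.1]{CL}.

A basic $b\in B(M)$ is basic in $G$ exactly when $\chi_b$ is trivial on $A$. In that case $M_b$ is a Levi subgroup of $G_b$. Every Levi subgroup of every $G_b$ arises in this way.

\begin{theorem}\label{thm:cocycle}
Let $\Pi\subset\Pi_{\phi_M}$ be a packet, with stabilizer $W_\Pi$ in $W_\phi$. There are a subgroup $\mathfrak{N}_\Pi\subset\mathfrak{N}_\phi$, a central extension $\tilde{\mathfrak{N}}_\Pi$ of it by $\C^\times$, and an exact sequence
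\[ 1\to\tilde S_\Pi/A\to\tilde{\mathfrak{N}}_\Pi\to W_\Pi\to1, \]
such that the following holds for every $b$ that is basic in $G$ and every $\sigma\in\Pi_b$.
\begin{enumerate}
\item The group $W_\sigma$ is the stabilizer of $\rho_\sigma$ in $W_\Pi$.
\item The inflation to $W_\sigma$ of the Knapp--Stein class $\mathbf{c}_\sigma$ for $G_b$ is the obstruction to extending $\rho_\sigma$ to the preimage of $W_\sigma$ in $\tilde{\mathfrak{N}}_\Pi$.
\item The commuting algebra of $I^{G_b}_{P_b}(\sigma)$ is isomorphic to that of the representation induced from $\rho_\sigma$ to the preimage of $R_\sigma$.
\end{enumerate}
Suppose moreover that $\Pi$ contains a generic representation $\sigma_0$ of $M(F)$, fixed by $W_\Pi$, with $\dim\rho_{\sigma_0}=1$. Then $\tilde{\mathfrak{N}}_\Pi$ splits.
\end{theorem}
\begin{proof}
Apply Theorem \ref{thm:category} to $M$ and to the preimage $M^+$ of $W_\Pi$ in $N_G(M)$. The Tits lifts of the elements of $W(M)$ to $\hat G$ are $\Gamma$-fixed, and they act on $\hat M$ by the pinned automorphisms. Their cocycle takes values in $A$ \cite[Lemma 2.1.A]{LS}. So they embed $(\hat M/A)\rtimes W_\Pi$ in $N_{\hat G}(\hat M)/A$. Put
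\[ \mathfrak{N}_\Pi=S^+_\Pi/A,\qquad \tilde{\mathfrak{N}}_\Pi=\tilde S^+_\Pi/A . \]

An element of $W(M)$ that fixes $(b,\sigma)$ preserves the packet of $\sigma$. Hence (1) follows from the equivariance in Theorem \ref{thm:category}.

The automorphism group of the point $b$ of $\Bun_M/W_\Pi$ is the preimage of $W_\Pi$ in $N_{G_b}(M_b)(F)$. So the obstruction of the object $\sigma$ of $\cM$ is the obstruction to extending $\sigma$ to its stabilizer in $N_{G_b}(M_b)(F)$. By \S\ref{sec:KS}, this is the inflation of $\mathbf{c}_\sigma$. An equivariant equivalence preserves obstructions, which proves (2).

Both algebras in (3) are group algebras of $R_\sigma$ twisted by this class, up to passing to the opposite algebra. Being semisimple, they are isomorphic.

Finally, $\mathbf{c}_{\sigma_0}$ is trivial. By (2), $\rho_{\sigma_0}$ extends to a character of $\tilde{\mathfrak{N}}_\Pi$, and this character is a splitting.
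\end{proof}

Indexing by contragredients inverts the obstruction. That convention gives the form of (2) found in \cite{CL}.

\subsection{Examples}
The next result identifies our groups with the expected ones when the packet is understood by other means. Fix the Whittaker datum attached to a pinning. Write $\Pi_\phi(G)$ for the members of $\Pi_\phi$ with $b=1$.

\begin{proposition}\label{prop:exact}
Let $\phi$ be discrete, and assume one of the following.
\begin{enumerate}
\item The set $\Pi_\phi$ is the L-packet of $\phi$ in a refined local Langlands correspondence that satisfies the endoscopic character identities, as in \cite[Theorem 1.0.2]{HKW}.
\item The set $\Pi_\phi(G)$ is a single $G_{\mathrm{ad}}(F)$-orbit with $|S_\phi/\hat Z|$ elements, exactly one of which is generic.
\end{enumerate}
Then $\Pi_\phi$ is a single packet, $S_\Pi=S_\phi$, and the generic member $\pi_0$ has $\dim\rho_{\pi_0}=1$. If (1) or (2) holds for $\phi_M$, then Theorem \ref{thm:cocycle} holds with $\tilde{\mathfrak{N}}_\Pi=\C^\times\times\mathfrak{N}_\phi$.
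\end{proposition}
\begin{proof}
Assume (1). By \eqref{eq:EP} and \cite[Theorem 1.0.2]{HKW}, the integers $n_V(\pi',\pi)$ are the tensor product multiplicities of the corresponding representations of $S_\phi$. Hence there is one packet, and
\[ \dim(V\otimes\End\,\rho_{\pi_0})^{S_\Pi}=\dim V^{S_\phi}\quad\text{for all }V. \]
The left side is at least $\dim V^{S_\Pi}$, and $S_\Pi\subset S_\phi$. Equality for all $V$ forces $S_\Pi=S_\phi$ and $\dim\rho_{\pi_0}=1$.

Assume (2). The stable character of a packet is $G_{\mathrm{ad}}(F)$-invariant, so there is one packet. Then
\[ |S_\phi/\hat Z|\le\sum_{\pi\in\Pi_\phi(G)}(\dim\rho_\pi)^2=|S_\Pi/\hat Z| , \]
which gives the same conclusions.

For the last assertion, $W_\phi$ preserves the unique packet. It fixes the generic member, because it acts on $M$ through pinned automorphisms. So $\mathfrak{N}_\Pi=\mathfrak{N}_\phi$, and the extension splits by Theorem \ref{thm:cocycle}.
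\end{proof}

Condition (2) is the familiar structure of the packets of the Levi subgroups of $\SL(N)$ \cite{HS}, and it involves the quasisplit form only. Theorem \ref{thm:cocycle} then determines the cocycles on all the inner forms, where \cite{CL} shows that they can be non-trivial.

\begin{example}
The smallest case with monodromy shows why the quotient is needed. Let $G=\mathrm{PGL}(2)$, and let $\phi$ be the parameter of the Steinberg representation. The packet consists of $\St$ and the trivial representation $\mathbf{1}'$ of the anisotropic form, and $S_\Pi=\{\pm1\}$.

Let $V$ be the standard representation of $\SL_2(\C)$. Then $T_V\mathbf{1}'$ is the shifted compactly supported cohomology of the Drinfeld half-plane. It has $\St$ in degree $0$ and the trivial representation $\mathbf{1}$ in degree $1$. The standard module with subrepresentation $\St$ and quotient $\mathbf{1}$ is negligible, so $\mathbf{1}[-1]\simeq\St$ in $\cQ$. Hence $T_V\mathbf{1}'\simeq\St\oplus\St$ in $\cQ$. This agrees with the decomposition of $V\otimes\mathrm{sgn}$ under $\{\pm1\}$, and with Dat's computation \cite{Da}.
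\end{example}

\end{document}
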